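# The Thurston Set Is Not a Spine

Claude

*Autonomous unpublished manuscript*

## Synopsis

The Thurston set $\chi_g$ consists of the marked closed hyperbolic surfaces of genus $g$ that are filled by their shortest closed geodesics. Thurston proposed it as a spine for the Teichmüller space $\mathcal T_g$. We show that $\chi_g$ is not contractible for any $g\ge 8$, so it is not a deformation retract of $\mathcal T_g$. For infinitely many $g$, we also show that no continuous map from $\mathcal T_g$ into $\chi_g$ commutes with the mapping class group. In these genera, $\chi_g$ does not even contain a spine.

## 1. Introduction

### 1.1 Motivation and Background

Let $g\ge2$, and let $\mathrm{Mod}_g$ be the group of orientation-preserving mapping classes. For $X\in\mathcal T_g$, write $\mathrm{sys}(X)$ for the least length of a closed geodesic. A geodesic of this length is *systolic*. The *Thurston set* $\chi_g$ is the set of those $X$ whose systolic geodesics cut $X$ into disks. By a *spine* we mean a $\mathrm{Mod}_g$-equivariant deformation retract of $\mathcal T_g$, of any dimension.

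Thurston [Th] constructed a flow that increases the systole outside $\chi_g$. He concluded that $\mathcal T_g$ deforms equivariantly into $\chi_g$. Ji [Ji] and Fortier Bourque [FB1] objected that flow lines may move away from $\chi_g$, so that the conclusion does not follow. Irmer [Ir] takes the retraction onto $\chi_g$ to be valid, and asserts that $\chi_g$ contains a spine of dimension $4g-5$.

The claim has been tested in special cases. Gao–Wang [GW] verified its analogue along a Teichmüller curve, and An–Chen–Irmer–Schmutz Schaller [ACIS] determined $\chi_2$. The dimension of $\chi_g$ is studied in [FB1, Ma]. Dey–Saha–Sanki [DSS] constructed systole-increasing paths inside $\chi_g$. Dey's thesis [De], which is the starting point of this paper, lists the contractibility of $\chi_g$ as an open problem.

### 1.2 Central questions and the main results

**Question 1.** Is $\chi_g$ a spine? Is it at least contractible?

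**Theorem 1.1.** *For every $g\ge8$, the Thurston set $\chi_g$ has non-zero reduced Čech cohomology with coefficients in $\mathbb Z/2$. In particular, it is not contractible and it is not a retract of $\mathcal T_g$.*

Thurston's claim is sometimes read in a weaker form, which Theorem 1.1 does not exclude.

**Question 2.** Can $\mathcal T_g$ be deformed equivariantly *into* $\chi_g$, or into every invariant neighbourhood of $\chi_g$?

**Theorem 1.2.** *For infinitely many $g$, the set $\chi_g$ has a $\mathrm{Mod}_g$-invariant open neighbourhood $U$ such that there is no continuous $\mathrm{Mod}_g$-equivariant map $\mathcal T_g\to U$. In particular, $\chi_g$ contains no spine.*

These theorems contradict Thurston's claim and the statements of [Ir] recalled above. They do not bear on spines lying elsewhere in $\mathcal T_g$. We do not decide whether $\chi_g$ is connected, or whether it is contractible for $3\le g\le7$.

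Both proofs examine the fixed set of a finite group of mapping classes. Lacoste [La] and Fortier Bourque [FB2] used fixed points to rule out other candidate spines, and Pettet–Souto [PS] disproved the contractibility of a candidate for flat tori. The usual test is to find an isolated fixed point missed by the candidate. It cannot work here, since all such points lie in $\chi_g$. We show instead that $\chi_g$ meets certain fixed sets in disconnected sets.

### 1.3 Outline of the paper

Section 2 states the known results that we use. Section 3 proves Theorem 1.1 with explicit right-angled polygons. Section 4 proves Theorem 1.2 with branched covers of the icosahedron. The last two sections are independent.

## 2. Hyperbolic Surfaces and Group Actions

We use two standard facts freely. First, the systolic geodesics of a surface close to $X$ are among the homotopy classes of those of $X$. Second, if a set of closed geodesics fills, then every closed geodesic crosses one of them transversally. For hyperbolic trigonometry we refer to [Bu].

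**Theorem 2.1** (see [MS]). *Let a finite group $H$ act by isometries on $X\in\mathcal T_g$, possibly reversing orientation. Lifting structures identifies the Teichmüller space of the orbifold $X/H$ with the fixed set $\mathcal T_g^H$.*

Such a group preserves $\chi_g$. We write $\chi_g^H=\chi_g\cap\mathcal T_g^H$.

**Theorem 2.2** (Smith; see [Bre, Chapter III, §7]). *Let a finite $2$-group act on a finite-dimensional metrizable space with the mod $2$ Čech cohomology of a point. Then the fixed set also has the mod $2$ Čech cohomology of a point. In particular, it is connected.*

The next two results are needed only in Section 4.

**Theorem 2.3** (Brooks [Bro, Lemma 3.1]; see also [PW]). *For every $\varepsilon>0$ there is $m_0$ with the following property. Let $S$ be a finite-area hyperbolic surface whose cusps are bounded by disjoint embedded horocycles of length at least $m_0$. Give its conformal compactification $\bar S$ the hyperbolic metric. Then every closed geodesic $\gamma$ of $\bar S$ is homotopic to the image of a closed geodesic of $S$ of length at most $(1+\varepsilon)\ell(\gamma)$.*

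**Theorem 2.4.** *Let $R$ be a finite symmetrized set of words in a finitely generated free group $F$, satisfying the small cancellation condition $C'(1/6)$.*

1. (Greendlinger; see [LS, Theorem V.4.5].) *A non-trivial cyclically reduced word in $\langle\langle R\rangle\rangle$ either lies in $R$ or, read cyclically, contains a family of at most six disjoint subwords of relators. The lengths of these subwords, as fractions of their relators, add up to more than $5/3$.*
2. (Wise [Wi], Agol [Ag].) *The group $F/\langle\langle R\rangle\rangle$ is residually finite.*

## 3. Non-contractibility of the Thurston Set

Throughout this section, $g\ge8$ and $k=g-2\ge6$. We find a group $H$ of order $8$ such that $\chi_g^H$ has an isolated point and at least one other point.

### 3.1 Surfaces from coloured polygons

Let $H\cong(\mathbb Z/2)^3$ be generated by commuting involutions $A,B,C,D$, called *colours*, subject to $ABCD=1$. Consider a right-angled hyperbolic polygon $P$ whose $g+3$ sides are, in cyclic order,
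$$L_0,\ L_1,\ \dots,\ L_k,\ M,\ N,\ W,\ V.$$
Give $L_j$ the colour $A$ if $k-j$ is even, and $B$ if it is odd. Give $M,N,W,V$ the colours $D,A,D,C$, respectively.

Sending each side reflection to its colour maps the reflection group of $P$ onto $H$. The kernel preserves orientation, because the relations of $H$ have even length. It is torsion-free, because adjacent sides have different colours. It therefore defines a closed orientable surface $X(P)$, tiled by eight copies of $P$. This surface has area $8(g-1)\pi/2$, so it has genus $g$.

Fix a marking. By Theorem 2.1, the map $P\mapsto X(P)$ identifies the space of these labelled polygons with $\mathcal T_g^H$.

Put $z=V\cap W$, and $z_j=L_{j-1}\cap L_j$ for $1\le j\le k$. Two kinds of segment in $P$ will matter.

* A common perpendicular of length $d$ between non-adjacent sides lifts to closed geodesics. Their length is $2d$ if the two sides have the same colour, and $4d$ otherwise. Every side is the common perpendicular of its two neighbours.
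* The *diagonal* $[z,z_j]$ lifts to closed geodesics of length $2d(z,z_j)$, because $CD=AB$.

### 3.2 Construction of the polygons

We construct polygons $P(t)$ with
$$|L_1|=\dots=|L_{k-1}|=|M|=|N|=t,\qquad |L_k|=t/2.\tag{3.1}$$
All these sides lift to geodesics of length $2t$. At most one polygon satisfies (3.1). Indeed, these lengths determine the lines of all sides except $V$, and $V$ is the common perpendicular of $W$ and $L_0$.

Put $c=\cosh(t/2)$ and $y=c^2-1$. We let $t$ range over the interval $I$ on which $1.475\le c\le1.48$. Define positive numbers $\sigma,h,\eta$ by
$$\cosh\sigma=y,\qquad \sinh^2h=\frac1{y-1},\qquad \eta=t-h,$$
and set
$$\alpha=\cosh h\,\sinh t\,\sinh\eta,\qquad \rho_\pm=\tfrac12\sinh h\,(\sinh t\cosh\eta\pm\cosh t),$$
$$\mu=\rho_+e^{-k\sigma},\qquad \nu=\rho_-e^{k\sigma},\qquad \beta_j=\alpha+\mu e^{j\sigma}+\nu e^{-j\sigma}.$$
Since $\coth^2h=y$, expanding the product $\rho_+\rho_-$ gives
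$$\alpha^2=\cosh^2h+4y\mu\nu.\tag{3.2}$$

Our numerical input consists of the following values at the ends of $I$. They do not depend on $k$, and each is correct to within $10^{-4}$.

| $c$ | $\cosh t$ | $\cosh h$ | $e^\sigma$ | $\sinh\eta$ | $\alpha$ | $\rho_+$ | $\rho_-$ |
|---|---|---|---|---|---|---|---|
| 1.475 | 3.3513 | 2.5873 | 1.7938 | 0.2788 | 2.3073 | 7.9602 | −0.0366 |
| 1.480 | 3.3808 | 2.5004 | 1.8362 | 0.3272 | 2.6424 | 7.7677 | 0.0197 |

On $I$, the functions $\sigma$ and $\eta$ increase, while $h$ and $\rho_+-\rho_-=(2c^2-1)/\sqrt{c^2-2}$ decrease. Hence, throughout $I$,
$$\begin{gathered}3.35<\cosh t<3.39,\qquad 6.25<\cosh^2h<6.7,\qquad \sinh\eta>0.27,\\ e^\sigma<1.837,\qquad e^{k\sigma}>33.3,\qquad \rho_+-\rho_-<8.\end{gathered}\tag{3.3}$$

At the left end of $I$ we have $0<\mu<0.241$ and $\nu<-1.19$. So $\mu>\nu$ and $\beta_0<3/2$ there. At the right end, $\nu>0.63>\mu$. The difference $\mu-\nu$ has the sign of the strictly decreasing function $1-\cosh\eta\,\tanh t\,\tanh k\sigma$. Thus there is a unique $t_*\in I$ at which $\mu=\nu$.

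By (3.2), $\beta_0(t_*)>2.5$. Let $t_1$ be the largest parameter below $t_*$ with $\beta_0=3/2$. On $[t_1,t_*]$ we have $\mu\ge\nu$ and $\mu>0$, so
$$\beta_j\ge\beta_0\ge3/2>c\qquad(j\ge0).\tag{3.4}$$

**Lemma 3.1.** *For $t$ in a neighbourhood of $[t_1,t_*]$ there is a polygon $P(t)$ satisfying (3.1). It depends continuously on $t$, and $|L_0|=t/2$ exactly when $t=t_*$. For $t\in[t_1,t_*]$ the following hold.*

1. *Non-adjacent sides are at distance at least $t$ if they have the same colour, and at least $t/2$ otherwise. Equality holds exactly when their common perpendicular is one of $L_1,\dots,L_k,M,N$, or when it is $L_0$ and $t=t_*$.*
2. *The distances $d(V,M)$, $d(V,N)$, and $d(L_i,L_j)$ for $|i-j|\ge3$, all exceed $t$.*
3. *$\cosh d(W,L_j)=\beta_j$.*

*Proof.* We work in the hyperboloid model, with $\langle a,b\rangle=a_1b_1+a_2b_2-a_3b_3$, and write $[a,b]=-\langle a,b\rangle$. Two lines with unit normals $a,b$ are orthogonal if $[a,b]=0$. They are at distance $d>0$ if $[a,b]=\cosh d$. Put
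$$p_j=(\sinh j\sigma,0,\cosh j\sigma),\qquad e_j=(\cosh j\sigma,0,\sinh j\sigma),\qquad u=(0,1,0).$$
Let $t\in[t_1,t_*]$. The outward unit normals of the sides will be
$$\begin{aligned}
l_j&=\sinh h\;p_j+\cosh h\;u,\\
m&=e_k,\\
n&=\sinh\eta\;p_k-\cosh\eta\;u,\\
w&=\sinh t\,(\cosh\eta\;p_k-\sinh\eta\;u)-\cosh t\;e_k,\\
v&=\sinh x\;q-\cosh x\;e_0,
\end{aligned}$$
where $q=\cosh h\;p_0+\sinh h\;u$ and $x$ is still to be chosen.

We have $[w,l_j]=\beta_j$ and $[w,e_0]=(\mu-\nu)/\sinh h$. The basis $(l_0,e_0,q)$ is orthonormal, so
$$[w,q]^2=[w,e_0]^2+\beta_0^2-1>[w,e_0]^2.$$
The number $[w,q]=(\mu+\nu)\coth h+\alpha\tanh h$ is positive at $t_*$. It never vanishes, so it is positive on $[t_1,t_*]$. We may therefore define $x$ by $\tanh x=[w,e_0]/[w,q]$. Then $[v,w]=0$, and $x$ has the sign of $t_*-t$.

Cyclically consecutive normals are now orthogonal. Apart from $[w,l_j]$, the remaining products are given below; the last three bounds use $x\ge0$.
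$$\begin{aligned}
[l_i,l_j]&=\frac{\cosh((i-j)\sigma)-y}{y-1},\\
[m,l_j]&=\sinh h\,\sinh((k-j)\sigma),\\
[n,l_j]&=\sinh h\,\sinh\eta\,\cosh((k-j)\sigma)+\cosh h\cosh\eta,\\
[m,w]&=\cosh t,\\
[v,l_j]&\ge\sinh h\,\sinh j\sigma,\\
[v,m]&\ge\cosh k\sigma,\\
[v,n]&\ge\sinh\eta\,\sinh k\sigma.
\end{aligned}$$
Using $2y+1=\cosh t$ and $\sinh h\sinh\sigma=c$, we find
$$[l_j,l_{j+2}]=[n,l_k]=\cosh t,\qquad [m,l_{k-1}]=c,\qquad [v,l_1]=\cosh(x+t/2).$$
In each of the first three families, the product increases strictly with the difference of the indices. Also $[v,l_j]>c$ for $j\ge2$. By (3.3), both $[v,m]$ and $[v,n]$ exceed $4>\cosh t$.

Together with (3.4), this shows that $[a,b]>1$ for all non-consecutive normals. The point $p_k$ lies in every half-plane $\langle\,\cdot\,,a\rangle\le0$. Hence the outer half-planes of non-consecutive lines have disjoint closures, while consecutive lines meet orthogonally. So the lines bound a compact right-angled polygon, with sides in the required order.

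The formulas above give (3.1), the equality $|L_0|=t/2+x$, and assertions 1–3. The inequalities needed for existence are strict, so the construction extends to a neighbourhood of $[t_1,t_*]$. ∎

Let $\delta(t)=\min_j d(z,z_j)$ be the length of a shortest diagonal of $P(t)$.

**Lemma 3.2.** *We have $\delta(t_*)>t_*$, and there is $t_0\in(t_1,t_*)$ with $\delta(t_0)=t_0$.*

*Proof.* The triangle with vertices $z$, $V\cap L_0$ and $z_1$ is right-angled, so
$$\cosh d(z,z_1)=\cosh|L_0|\,\cosh|V|=\beta_0\cosh|L_0|.\tag{3.5}$$

*Step 1: $t=t_*$.* Here $x=0$. So $V$ is perpendicular at $p_0$ to the axis containing the points $p_j$, and $z$ projects to $p_0$. The vertices $z_j$ all have the same signed distance from this axis. They project to the points at distance $(j-\frac12)\sigma$ from $p_0$. Thus $z_1$ is the closest to $z$, and
$$\cosh\delta(t_*)=c\beta_0>1.475\cdot2.5>\cosh t_*.$$

*Step 2: $t=t_1$.* Here $\alpha+\mu+\nu=3/2$. We must have $\nu<0$, since otherwise (3.2) gives $\alpha>2.5$. So $\rho_-<0$, and (3.3) gives $\mu<8/33.3<0.241$.

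We claim that $\nu\ge-1.1$. If not, then $\alpha>2.6-\mu$. On the other hand, (3.2) and $y>1.175$ would give
$$\alpha^2<6.7-5.17\mu<(2.6-\mu)^2,$$
a contradiction. It follows that
$$\beta_1=\tfrac32+\mu(e^\sigma-1)-\nu(1-e^{-\sigma})<1.5+0.241\cdot0.837+1.1\cdot0.456<2.21.$$

The lines of $L_1,L_0,V,W$ and the common perpendicular of $W$ and $L_1$ bound a right-angled pentagon. Hence $\beta_1=\sinh|L_0|\,\sinh|V|$. As $\cosh|V|=3/2$, equation (3.5) yields
$$\cosh^2d(z,z_1)=\tfrac94+\tfrac95\beta_1^2<11.05<3.35^2.$$
Thus $\delta(t_1)<t_1$, and $t_0$ exists by continuity. ∎

### 3.3 The systolic geodesics

As in [FB1], we bound lengths by cutting geodesics into arcs between sides of the polygon.

**Lemma 3.3.** *Let $t\in[t_1,t_*]$ satisfy $\delta(t)\ge t$. Then $\mathrm{sys}(X(P(t)))=2t$. The systolic geodesics are exactly the lifts of the sides $L_1,\dots,L_k,M,N$, of the side $L_0$ if $t=t_*$, and of the diagonals of length $t$.*

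*Proof.* The listed geodesics have length $2t$. By Lemma 3.1(1), the lifts of all other common perpendiculars are longer. So are the lifts of all other diagonals. It suffices to show that a closed geodesic $\gamma$ of length at most $2t$ is a lift of a common perpendicular or of a diagonal.

This is clear if $\gamma$ lies over the boundary of $P(t)$. Otherwise $\gamma$ projects to a closed billiard path. Record the cyclic sequence of sides that it meets, recording both sides when it meets a vertex. The product of the corresponding reflections represents $\gamma$. So the sequence is non-empty, and its colours multiply to $1$.

**Case 1: two different sides of the same colour occur.** They are at distance at least $t$, and the path travels from one to the other and back. It must therefore run along their common perpendicular.

**Case 2: some side $E$ occurs at least twice.** Between consecutive occurrences of $E$, the path meets a side not adjacent to $E$. Indeed, reflections in the neighbours of $E$ preserve the line of $E$. Without such a side, the unfolded geodesic would cross one line twice.

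The path thus contains at least two excursions from $E$ to a non-adjacent side and back. Each has length at least $t$. Equality is forced, so the path runs along a common perpendicular.

**Case 3: each colour occurs at most once.** The product is trivial, so each colour occurs exactly once. The four sides are pairwise within distance $t$, and $V$ is the only side of colour $C$. By Lemma 3.1(2), they are $V,W,L_{j-1},L_j$ for some $j$.

If $V$ and $W$ are consecutive in the sequence, then $\gamma$ is represented by the product of the half-turns about $z$ and $z_j$. So it is a lift of $[z,z_j]$. The same holds whenever $j=1$, because the reflections in $V$ and $L_0$ commute.

In the remaining situation, $j\ge2$ and the sequence alternates between $\{V,W\}$ and $\{L_{j-1},L_j\}$. By Lemma 3.1(1), each of the four arcs is then longer than $t/2$. This is impossible. ∎

We can now prove the first main result, which we restate.

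**Theorem 1.1.** *For every $g\ge8$, the set $\chi_g$ has non-zero reduced mod $2$ Čech cohomology. In particular, it is not contractible and it is not a retract of $\mathcal T_g$.*

*Proof.* Put $X_*=X(P(t_*))$ and $X_0=X(P(t_0))$. By Lemmas 3.2 and 3.3, these surfaces have different systoles. So they are distinct points of $\mathcal T_g^H$.

*Step 1: both surfaces lie in $\chi_g$.* The systolic geodesics of $X_*$ are the lifts of the sides in
$$\mathcal E=\{L_0,\dots,L_k,M,N\}.$$
Each complementary region consists of four copies of $P(t_*)$ around a lift of $z$, and is a disk.

The systolic geodesics of $X_0$ include the lifts of $L_1,\dots,L_k,M,N$ and of a diagonal $[z,z_j]$. This diagonal cuts $P(t_0)$ into two convex pieces. The only non-systolic sides of the first piece are the adjacent sides $V$ and $L_0$. The only non-systolic side of the second is $W$. A complementary region of these geodesics therefore consists of four copies of the first piece around a lift of $V\cap L_0$, or of two copies of the second piece glued along $W$. Both are disks.

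*Step 2: $X_*$ is isolated in $\chi_g^H$.* Let $X(P)\in\chi_g^H$ be close to $X_*$. Its set of systolic geodesics is $H$-invariant and is contained in that of $X_*$. So it consists of all lifts of some of the sides in $\mathcal E$.

Suppose that a side $E\in\mathcal E$ is omitted. Choose $E'\in\{V,W\}$ not adjacent to $E$. A lift of the common perpendicular of $E$ and $E'$ is a closed geodesic. The only lifts of sides that it crosses transversally are lifts of $E$ and $E'$. It therefore crosses no systolic geodesic, contradicting $X(P)\in\chi_g$.

Hence all sides in $\mathcal E$ lift to geodesics of one length $2t$, with $t$ near $t_*$. This means that $P$ satisfies (3.1) and $|L_0|=t/2$. So $P=P(t)$, and Lemma 3.1 gives $t=t_*$.

*Step 3: conclusion.* By Steps 1 and 2, the set $\chi_g^H$ is disconnected. Since $H$ is a $2$-group, Theorem 2.2 shows that $\chi_g$ does not have the mod $2$ cohomology of a point. A retract of $\mathcal T_g\cong\mathbb R^{6g-6}$ would be contractible. ∎

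## 4. Equivariant Maps into the Thurston Set

In this section, we find a two-dimensional fixed set containing a surface that is rigid by symmetry. We enclose this surface by a compact set of surfaces whose systolic geodesics do not fill.

### 4.1 Symmetric ideal icosahedra

Let $\Gamma=\mathrm{PSL}(2,\mathbb Z)$, and let $F$ be its principal congruence subgroup of level $5$. The surface $Y_0=\mathbb H/F$ is a sphere with twelve cusps. The Farey tessellation descends to an ideal triangulation of it with the combinatorics of the icosahedron.

The map $\tau(\zeta)=\zeta+1$ acts on $Y_0$ as a rotation of order $5$. We call its two fixed cusps the *poles*; one of them is $\infty$. Choose a $\tau$-invariant simple closed curve, the *equator*, that crosses each of the ten middle edges once and meets no other edge. It separates two *caps*, each containing a pole and its five neighbours.

Let $\mathcal Y$ be the space of marked complete finite-area hyperbolic structures on this punctured sphere for which $\tau$ is an isometry. This is the Teichmüller space of the four-punctured sphere $Y_0/\langle\tau\rangle$.

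Given $Y\in\mathcal Y$, choose the horocycle of length $5$ at every cusp. The *$\lambda$-length* of an edge is $e^{d/2}$, where $d$ is the signed distance along it between the horocycles. We recall two facts from [Pe]. The $\lambda$-lengths are global coordinates on the space of surfaces with chosen horocycles. In a triangle with $\lambda$-lengths $\lambda_1,\lambda_2,\lambda_3$, the horocyclic arc between the first two edges has length $\lambda_3/(\lambda_1\lambda_2)$.

On $Y_0$, all $\lambda$-lengths equal $1$. For a cusp $v$, let $\Pi_v(Y)$ be the product of the $\lambda$-lengths of the five edges at $v$.

**Lemma 4.1.** *There is a continuous function $\varphi:\mathcal Y\to(0,\infty)$ such that $\Pi_v=\varphi\,\Pi_p$ whenever $p$ is a pole and $v$ is not. Moreover, $\varphi(Y_0)=1$ and the set $\{\varphi\le2\}$ is compact.*

*Proof.* There are six $\tau$-orbits of edges. Let $a,a'$ be the $\lambda$-lengths at the two poles, $b,b'$ those of the pentagons around them, and $x,y$ those of the middle edges. The horocycles at the poles have length $5$, so $b=a^2$ and $b'=a'^2$. Put $\kappa=2+x/y+y/x$. The other horocycles give
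$$\frac\kappa b+\frac{b'}{xy}=5=\frac\kappa{b'}+\frac b{xy}.$$
Hence $b=b'$ and $\kappa+b^2/(xy)=5b$.

Now $\Pi_p=a^5$ and $\Pi_v=ab^2xy=a^5xy$, so we take $\varphi=xy$. If $\varphi\le2$, then $4\le\kappa\le5b-b^2/2$. This confines $b$ and $x/y$ to compact subsets of $(0,\infty)$. Finally, $xy=b^2/(5b-\kappa)\ge b/5$. ∎

Let $Z=\{\varphi=2\}$. It is compact.

### 4.2 Construction of the covers

For $v=\gamma(\infty)$ with $\gamma\in\Gamma$, put $Q_v=\gamma\tau^5\gamma^{-1}\in F$. The elements $Q_\infty,Q_1,\dots,Q_5$ are loops around the six cusps of one cap, and they freely generate its fundamental group. For a positive integer $s$, set
$$r=\prod_{j=1}^5Q_\infty^{\,s}\,Q_j^{\,s}.$$
The conjugates $\gamma r\gamma^{-1}$, for $\gamma\in\Gamma$, form finitely many conjugacy classes of $F$. Call such a conjugate *polar* if $\gamma(\infty)$ represents a pole. In that case $\gamma$ preserves the pair of caps up to isotopy, so the conjugate is represented by a loop in a cap.

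**Lemma 4.2.** *For large $s$, the element $r$ is hyperbolic. Moreover, on every $Y\in Z$, each polar conjugate is strictly shorter than each non-polar conjugate.*

*Proof.* In the holonomy of $Y$, the element $Q_v$ acts on $\mathbb R^2$, up to sign, by
$$\xi\longmapsto\xi+5\det(\xi_v,\xi)\,\xi_v.$$
Here the vector $\xi_v$ represents the chosen horocycle, and $|\det(\xi_v,\xi_{v'})|$ is the $\lambda$-length between $v$ and $v'$. Extracting the leading term in $s$, we obtain
$$(5s)^{-10}\,\bigl|\operatorname{tr}_Y(\gamma r\gamma^{-1})\bigr|\longrightarrow\prod_{j=1}^5\det(\xi_{\gamma\infty},\xi_{\gamma j})^2=\Pi_{\gamma\infty}(Y)^2,$$
uniformly on $Z$. By Lemma 4.1, the limit for a non-polar conjugate is four times the limit for a polar one. ∎

Fix such an $s$, and let $L(Y)$ be the least length on $Y$ of a $\Gamma$-conjugate of $r$. By compactness, there is $\varepsilon\in(0,\frac12)$ such that every non-polar conjugate is longer than $(1+\varepsilon)L(Y)$ for all $Y\in Z$.

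**Lemma 4.3.** *There is $n\ge1$ such that, for every $m_1$, some finite-index subgroup $K<F$, normal in $\Gamma$, has the following properties.*

1. *$K$ contains $r^n$, and the order of $Q_\infty$ in $F/K$ exceeds $m_1$.*
2. *For $Y\in Z$, every hyperbolic element of $K$ of length at most $(1+\varepsilon)nL(Y)$ is the $\pm n$-th power of a polar conjugate of $r$.*

*Proof.* *Step 1: small cancellation.* Cutting along a spanning tree of the icosahedron gives an ideal polygon. Use its side pairings as a basis of $F$. Let $r_1,r_2,\dots$ be cyclically reduced representatives of the finitely many $F$-conjugacy classes of $\Gamma$-conjugates of $r^{\pm1}$. Let $R$ consist of the cyclic permutations of the words $r_i^n$. Then $\langle\langle R\rangle\rangle$ is normal in $\Gamma$.

Suppose that two words of $R$, coming from $r_i$ and $r_j$, share an initial segment of length $|r_i|+|r_j|$. Then their periods commute, and are positive powers of one word. These periods have the same translation length on $Y_0$, so the two words are equal. Pieces therefore have length bounded independently of $n$, and $R$ satisfies $C'(1/6)$ for large $n$.

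Similarly, a power of a peripheral word shares only boundedly long subwords with the $r_i^n$. By Theorem 2.4(1), the group $\langle\langle R\rangle\rangle$ contains no parabolic element when $n$ is large.

*Step 2: lengths in $\langle\langle R\rangle\rangle$.* A closed geodesic of $Y$ crosses the edges of the tree in the order given by its cyclically reduced word. Suppose that this word contains a fraction $\theta$ of a relator coming from $r_i$. The corresponding arc lifts to an arc from an edge $E$ to $\hat r^{\,q}E$. Here $q\ge\theta n-2$, and $\hat r$ is a conjugate of $r_i$ whose axis crosses $E$.

Orthogonal projection to this axis does not increase length. It maps $E$ to an interval whose length is bounded uniformly for $Y\in Z$, since only finitely many such pairs occur modulo $F$. The arc therefore has length at least $\theta nL(Y)-C$, with $C$ independent of $n$ and $Y$.

By Theorem 2.4(1), every non-trivial element of $\langle\langle R\rangle\rangle$ that is not conjugate to a relator has length at least $\frac53nL(Y)-6C$. Fix $n$ so large that this exceeds $\frac32nL(Y)$ on $Z$. By the choice of $\varepsilon$, property 2 then holds for $\langle\langle R\rangle\rangle$.

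*Step 3: passing to finite index.* Only finitely many hyperbolic conjugacy classes of $F$ have length at most $\frac32nL(Y)$ for some $Y\in Z$. Consider those lying outside $\langle\langle R\rangle\rangle$, together with the elements $Q_\infty^j$ for $1\le j\le m_1$. By Theorem 2.4(2), some finite-index normal subgroup of $F$ contains $\langle\langle R\rangle\rangle$ and omits all of them. Let $K$ be the intersection of its finitely many $\Gamma$-conjugates. ∎

### 4.3 The obstruction

We now restate and prove the second main result.

**Theorem 1.2.** *For infinitely many $g$, the set $\chi_g$ has a $\mathrm{Mod}_g$-invariant open neighbourhood $U$ such that there is no continuous $\mathrm{Mod}_g$-equivariant map $\mathcal T_g\to U$.*

*Proof.* Apply Lemma 4.3 with $m_1$ larger than $s$ and larger than the constant $m_0$ of Theorem 2.3. Let $m>m_1$ be the common order of the elements $Q_v$ in $F/K$.

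For $Y\in\mathcal Y$, let $\tilde Y$ be the cover defined by $K$, and let $X(Y)$ be its conformal compactification. The genus satisfies
$$2g-2=[F:K]\,(10-12/m).$$
Since $[F:K]\ge m$, letting $m_1$ grow gives infinitely many genera.

Put $H=\langle F,\tau\rangle/K$. By Theorem 2.1, the map $Y\mapsto X(Y)$ identifies $\mathcal Y$ with $\mathcal T_g^H$. The larger group $\Gamma/K$ acts on $X_0=X(Y_0)$, with quotient a sphere with three cone points. So $X_0$ is the only fixed point of $\Gamma/K$ in $\mathcal T_g$. Both groups preserve orientation.

*Step 1: $X(Y)\notin\chi_g$ for $Y\in Z$.* The quotient of $X(Y)$ by $F/K$ is a sphere with twelve cone points of order $m$. Its orbifold group is an amalgam, along the equator, of two free products of six copies of $\mathbb Z/m$. The equator has infinite order in this group. So does every polar conjugate of $r$: as $m>s$, it is conjugate to a cyclically reduced word with ten syllables in one of the free products.

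The preimage of the equator therefore consists of essential simple closed curves in $X(Y)$. The $n$-th power of a shortest polar conjugate also lifts to an essential loop. The inclusion $\tilde Y\to X(Y)$ does not increase length, by the Schwarz lemma. Hence
$$\mathrm{sys}(X(Y))\le nL(Y).$$

The horocycles of length $1$ on $Y$ are embedded and disjoint. They lift to horocycles of length $m$ on $\tilde Y$. By Theorem 2.3, every systolic geodesic of $X(Y)$ is homotopic to the image of a closed geodesic of $\tilde Y$ of length at most $(1+\varepsilon)nL(Y)$. By Lemma 4.3, it is homotopic to a loop lying over a cap. So no systolic geodesic crosses the geodesic representative of a lift of the equator, and the systolic geodesics do not fill.

*Step 2: there is no equivariant map.* Let
$$U=\mathcal T_g\setminus\mathrm{Mod}_g\cdot X(Z).$$
This set is invariant, and it contains $\chi_g$ by Step 1. It is open because $Z$ is compact and the action is properly discontinuous.

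Suppose that $f:\mathcal T_g\to U$ is continuous and equivariant. The point $f(X_0)$ is fixed by $\Gamma/K$, so $f(X_0)=X_0$.

Let $\psi$ be the product of the left Dehn twists about the components of the preimage of the equator. It has infinite order and commutes with $H$. The points $\psi^jX_0$ therefore lie in $\mathcal T_g^H$ and leave every compact set. By Lemma 4.1, we have $\varphi>2$ at one of them.

By equivariance, $f$ fixes every point $\psi^jX_0$. Thus $f(\mathcal T_g^H)$ is a connected subset of $\mathcal T_g^H$ on which $\varphi$ takes the value $1$ and a value greater than $2$. It must meet $X(Z)$. This contradicts $f(\mathcal T_g)\subset U$. ∎
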